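\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,geometry}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\nn}{\mathbf n}
\newcommand{\K}{\mathbf K}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}
\title[]{On the formation of singularities for the binormal flow with a small anisotropy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The binormal flow is the Hamiltonian motion of a vortex filament whose energy is its length. It has singular solutions at the critical level of regularity, but smooth closed filaments never reach them. We prove that this global regularity is destroyed by an arbitrarily small smooth dependence of the line tension on the direction. For the perturbed flow, which is still local, Hamiltonian and scale invariant, there are smooth embedded closed filaments, close to any given curve, that become singular in finite time. A Hasimoto soliton loses its length by emitting Kelvin waves and collapses to a point. It leaves a spiral of critical regularity, whose energy density does not vanish at large frequencies.
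\end{abstract}

\section{Introduction}

In this paper we ask whether a smooth closed vortex filament can become singular in finite time. The classical model, due to Da Rios \cite{DaR}, is the binormal flow for a curve parametrized by arclength,
\begin{equation}\label{BF}
\chi_t=\chi_x\wedge\chi_{xx}.
\end{equation}
We refer to \cite{JeSe} for its link with the Euler equations, and to \cite{PJMW} for its recent derivation from the Gross--Pitaevskii equation.

The tangent $T=\chi_x$ solves the Heisenberg model $T_t=T\wedge T_{xx}$. Hasimoto \cite{Ha} observed that $T$ can be completed by a complex normal vector $N$ so that
\begin{equation}\label{frame}
T_x=\Re(\bar uN),\quad N_x=-uT,\quad T_t=\Re(\overline{iu_x}N),\quad N_t=-iu_xT+\tfrac i2|u|^2N,
\end{equation}
where $iu_t+u_{xx}+\frac12|u|^2u=0$.

The flow is invariant under $\chi\mapsto\lambda^{-1}\chi(\lambda^2t,\lambda x)$, and much is known about its singularities at the critical level of this scaling. Self-similar corners and spirals were studied in \cite{GRV,GV}, polygonal lines in \cite{BV1}, and rougher curves in \cite{BLTV}; see \cite{DMV} for a survey. For polygonal lines, Banica and Vega \cite{BV2} identified the energy
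\begin{equation}\label{Xi}
\Xi(T(t))=\lim_{k\to\infty}\int_k^{k+1}|\widehat{T_x}(t,\xi)|^2d\xi ,
\end{equation}
and proved that it is constant for $t>0$ and jumps at the singular time.

None of these singularities can arise from a smooth closed curve. Indeed \eqref{BF} conserves $\int|T_x|^2$, and smooth closed solutions are global. But this conservation law comes from complete integrability. The quantities that have a counterpart in a fluid, namely the length and the linear and angular impulses, are supercritical. It is therefore natural to ask whether global regularity is a robust property of filaments, or whether a Hamiltonian motion close to \eqref{BF} can create a critical singularity out of smooth data.\\

Equation \eqref{BF} is the flow of the length for the Marsden--Weinstein symplectic structure \cite{MW}. The energies that depend on first derivatives only, and are invariant under translations and reparametrizations, are the integrals $\int F(\chi_x)dx$ with $F$ homogeneous of degree one. They describe a line tension that depends on the direction. The corresponding flow is
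\begin{equation}\label{ABF}
\chi_x\wedge\chi_t+\partial_x\big(\nabla F(\chi_x)\big)=0 .
\end{equation}
It does not depend on the parametrization, it has the same scaling as \eqref{BF}, and it conserves $\int F(\chi_x)dx$ and the impulse $\int\chi\wedge\chi_xdx$. If we normalize $V=\chi_x$ by $F(V)=1$, it can be written
\begin{equation}\label{ABF2}
\chi_t=\nn\wedge\nn_x,\qquad V_t=\nn\wedge\nn_{xx},\qquad \nn=\nabla F(V).
\end{equation}
For $F(v)=|v|$ this is \eqref{BF}. Our main result is the following.

\begin{theorem}\label{th}
There exist an even function $G\in C^\infty(\mathbb S^2)$ and $\delta_0>0$ such that the following holds for every $0<\delta<\delta_0$ and
$$F(v)=|v|\big(1+\delta\,G(v/|v|)\big).$$
Let $\Gamma$ be a smooth embedded closed curve and $\varepsilon>0$. There are $t_0\in(0,\varepsilon)$, $L>0$ and a smooth solution $\chi:[-t_0,0)\times\R/L\mathbb Z\to\R^3$ of \eqref{ABF}, made of embedded curves at Hausdorff distance less than $\varepsilon$ from $\Gamma$, such that:
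\begin{enumerate}
\item[(i)] The maximum of the curvature of $\chi(t)$ lies between $C^{-1}|t|^{-1/2}$ and $C|t|^{-1/2}$.
\item[(ii)] $\chi$ extends continuously to $t=0$, and smoothly except at $x=0$. The curve $\chi(0)$ is Lipschitz and embedded, and its unit tangent $T(0,x)$ has no limit as $x\to0^+$. For some $\lambda\in(0,1)$, a half-turn $\mathcal R_\pi$ and all small $x\neq0$, we have $T(0,\lambda x)=\mathcal R_\pi T(0,x)$.
\item[(iii)] The Fourier coefficients of $T_x(0)$ are bounded and do not tend to zero.
\end{enumerate}
\end{theorem}

Thus global regularity for the binormal flow is unstable under $C^\infty$-small perturbations of its energy. To our knowledge this is the first blow-up from smooth closed curves for a local Hamiltonian filament equation with a uniformly convex line tension.

The mechanism is the following. A Hasimoto soliton of size $\ell$ rotates in the direction opposite to that of Kelvin waves, so it does not radiate. The anisotropy couples the two directions, and the soliton emits waves of slope about $\delta$. They carry its length away, which gives $\ell'\approx-\delta^2/\ell$. The proof turns this into an exact discretely self-similar solution. There are two difficulties: the equation is quasilinear, and the waves fill a region of size $\delta^{-2}\ell$, on which their nonlinear interaction is of order one.

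\begin{remark}
By (iii), the singular curve has the critical regularity considered in \cite{BV2}. The analogue of the energy \eqref{Xi} is zero for $t<0$, and its upper limit is positive and finite at $t=0$. So here this energy is produced by the dynamics. By (i), the integral in time of the squared maximal curvature diverges logarithmically, which may be compared with the criterion of Constantin, Fefferman and Majda \cite{CFM}.
\end{remark}

\begin{remark}
The theorem holds for every $G$ of the form \eqref{G} that satisfies the open condition \eqref{H}. We do not treat general anisotropies or the stability of the collapse, and we make no claim about the Euler equations.
\end{remark}

\begin{remark}
Damping of a bound state by resonant radiation is a classical idea \cite{KM,Si,SW}, and the emission of Kelvin waves by a soliton under non-Hamiltonian corrections to \eqref{BF} was studied in \cite{SC}. Self-similar profiles close to a soliton appear in \cite{BMR}, and discretely self-similar profiles for a wave equation in \cite{CIP}. We also use Kaup's explicit eigenfunctions \cite{Ka}, evolution in the space variable as in \cite{Ki}, gauged energies as in \cite{HO}, and integration backward from the singular time as in \cite{Me}.
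\end{remark}

The paper is organized as follows. In \S\ref{s2} we compute the waves emitted by the soliton and choose $G$. In \S\ref{s3} and \S\ref{s4} we study the regions near to and far from the soliton, and in \S\ref{s5} we match them. The behavior in space of the resulting profile is obtained in \S\ref{s6}, and Theorem \ref{th} is proved in \S\ref{s7}.

\section{The soliton and the waves that it emits}\label{s2}

We identify the horizontal part $v_\perp$ of $v\in\R^3$ with a complex number, and $\mathcal R_\theta$ is the rotation of angle $\theta$ about $e_3$. Profiles are $\pi$-periodic in $\theta$. We write $f=\sum_{n\in2\mathbb Z}f_ne^{in\theta}$, $\Av f=f_0$, $D=-i\partial_\theta$ and $\langle n\rangle=1+|n|$. The spaces $H^s$ refer to $\theta$. For $\tau\in I=[\frac14,\frac25]$ we set
$$\nu=\sqrt{1-\tau^2},\qquad\kappa=\sqrt{1+\tau^2},\qquad c=2\tau,\qquad k_\pm=\tau\pm\kappa .$$
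Until \S\ref{s5} included, constants and the symbol $o(1)$, which refers to $\delta\to0$, are uniform in the parameters. We take
\begin{equation}\label{G}
G(T)=\Re\big(g(|T_\perp|)\,\overline{T_\perp}^{\,2}\big),\qquad g\in C^\infty([0,1];\mathbb C),\quad g=0\text{ near }0 .
\end{equation}

\subsection{Self-similar variables}
Hasimoto's soliton \cite{Ha} is the solution $\mathcal R_tX_0(x-ct)+cte_3$ of \eqref{BF}, where
$$X_0(y)=(U_0(y),\,y-2\nu\tanh\nu y),\qquad U_0=Qe^{i\tau y},\qquad Q=2\nu\sech\nu y .$$
It has curvature $Q$ and torsion $\tau$. Let $T_0=X_0'$, and let $N_0$ be the Frenet normal plus $i$ times the binormal. Direct computations give
\begin{gather}
e_3\wedge X_0+ce_3-cT_0=T_0\wedge T_0',\quad N_0\cdot e_3=-Q'+i\tau Q,\quad N_0\cdot(T_0\wedge T_0')=iQ,\label{sol1}\\
\int(1-T_{0,3})dy=4\nu,\qquad\int\Im(\overline{U_0}U_0')dy=8\nu\tau .\label{sol2}
\end{gather}
As $y\to\pm\infty$ we have $T_0=e_3+O(Q)$ and $N_0=\overline{\upsilon_\pm}e^{-i\tau y}(e_1+ie_2)+O(Q)$, with $|\upsilon_\pm|=1$.

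For $b>0$ and $t<0$ we put
\begin{equation}\label{var}
\ell=\sqrt{2b|t|},\qquad\theta=-\frac{\log\ell}b,\qquad y=\frac x\ell+\frac cb,\qquad Y=by-c=\frac{bx}\ell .
\end{equation}
Let $F^\theta=F\circ\mathcal R_\theta$, let $T(\theta,y)$ be a unit vector, and set $V=T/F^\theta(T)$ and $\nn=\nabla F^\theta(V)$. Then $\mathcal R_\theta V(\theta,y)$ solves \eqref{ABF2} if and only if
\begin{equation}\label{E}
\mathcal E:=V_\theta+e_3\wedge V+YV_y-\nn\wedge\nn_{yy}=0 .
\end{equation}
Note that $\mathcal E\cdot\nn=0$ always. We shall take $b=\beta\delta^2$, with $\beta$ in a fixed compact subset of $(0,\infty)$, and $R=4|\log\delta|$, so that $Q(R)\lesssim\delta^3$.

For $|y|\le R$ we use the conformal coordinate $w\in\mathbb C$ given by
\begin{equation}\label{stereo}
T=\frac{(1-|w|^2/4)T_0+\Re(\bar wN_0)}{1+|w|^2/4}.
\end{equation}
In this coordinate the map $v\mapsto\nn\wedge D^2F^\theta(V)v$ on $\nn^\perp$ is a real $2\times2$ matrix of trace zero, which we write $-\K^{-1}$. Then $\K(\theta,y,w)$ has trace zero and $\K-i$ is $\delta$ times a smooth function. For small $w$ we have $\K=i$ when $|y|\geq R_0$, with $R_0$ fixed. We obtain
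\begin{equation}\label{core}
\K(\partial_wV)^{-1}\mathcal E=\mathcal L_{\K}w-\delta f_1-\mathcal N,\qquad \mathcal L_\K w=w_{yy}+\K w_\theta-\nu^2w+Q^2w-\tfrac12Q^2\bar w .
\end{equation}
Here $f_1=-iN_0\cdot\partial_\delta\mathcal E$, evaluated at $\delta=b=w=0$, has compact support in $y$ and contains only the harmonics $n=\pm2$. The remainder $\mathcal N(\theta,y,w,w_y)$ is smooth. If $(w,w_y)=O(\delta)$ in $H^3$, then by Taylor's formula
\begin{equation}\label{N}
\|\mathcal N\|_{H^3}\lesssim\delta^2,\qquad\|\partial_{(w,w_y)}\mathcal N\|_{H^3}\lesssim\delta .
\end{equation}
To identify the linear part in \eqref{core}, note that by \eqref{frame} a variation $\Re(\bar\zeta N)$ of a solution of the Heisenberg model solves $\zeta_t=i(\zeta_{xx}+|u|^2\zeta-\frac12u^2\bar\zeta)$. For the soliton, $u=Qe^{i\tau x+i(\nu^2-\tau^2)t}$ and $\zeta=wu/Q$.

\subsection{The linearized equation}
Let $\Lambda$ be the Fourier multiplier with $\Lambda_n=\sqrt{n+\nu^2}$ for $n\ge0$ and $\Lambda_n=-i\sqrt{|n|-\nu^2}$ for $n\le-2$. Thus $\Lambda^2=D+\nu^2$, $\Re\Lambda_n\ge0$, and $\Lambda_{-2}=-i\kappa$. We say that $w$ is outgoing if it is bounded and $w_y\pm\Lambda w\to0$ as $y\to\pm\infty$.

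\begin{lemma}\label{kernel}
The outgoing solutions of $\mathcal L_iw=0$ are the real combinations of $Q$ and $iQ'$.
\end{lemma}
\begin{proof}
The real and imaginary parts of $w_0$ solve $v''-\nu^2v+\frac12Q^2v=0$ and $v''-\nu^2v+\frac32Q^2v=0$. The bounded solutions of these equations are the multiples of $Q$ and of $Q'$ respectively.

For $n>0$ the pair $(v_1,v_2)=(w_{-n},\overline{w_n})$ solves
$$v_1''+(n-\nu^2+Q^2)v_1=\tfrac12Q^2v_2,\qquad v_2''-(n+\nu^2-Q^2)v_2=\tfrac12Q^2v_1 .$$
Let $A_k=e^{iky}(k+i\nu\tanh\nu y)^2$ and $B_k=-\frac14e^{iky}Q^2$. By substitution, a basis of solutions is given by $(A_k,B_k)$ with $k=\pm\sqrt{n-\nu^2}$, and $(B_k,A_k)$ with $k=\pm i\sqrt{n+\nu^2}$. At both ends $A_k$ is asymptotic to a nonzero multiple of $e^{iky}$. Boundedness excludes the last two solutions, and each outgoing condition excludes one of the first two.
\end{proof}

Consequently $\mathcal L_iw_1=f_1$ has a unique outgoing solution with harmonics $\pm2$. It depends continuously on $\tau$, and
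\begin{equation}\label{w1}
w_1=a_\pm e^{\pm i\kappa y-2i\theta}+O(Q)\quad\text{as }y\to\pm\infty,
\end{equation}
together with its derivatives. Our assumption on $G$ is that
\begin{equation}\label{H}
a_+(\tau)\ne0\ \text{ on }I,\qquad H(\tfrac14)>0,\qquad\text{where } H(\tau)=(\kappa-3\tau)|a_+|^2-(\kappa+3\tau)|a_-|^2 .
\end{equation}
It implies $H(\frac25)<0$, because $\kappa<3\tau$ at $\tau=\frac25$.

\begin{lemma}
There exists $g$ for which \eqref{H} holds.
\end{lemma}
\begin{proof}
Green's formula gives
$$2i\kappa(\kappa-i\nu)^2a_\pm=\int\big((f_1)_{-2}A_{\mp\kappa}+\overline{(f_1)_2}\,B_{\mp\kappa}\big)dy .$$
Take $g(r)=\gamma(r/\epsilon)$ with $\gamma\in C_c^\infty(0,\infty)$ and $\epsilon$ small. Since $|T_{0\perp}|=Q\sqrt{1-Q^2/4}$ and $Q^2/4\leq\nu^2<1$, the function $f_1$ is supported in two intervals of bounded length on which $Q\approx\epsilon$, one in each tail. There $z_0=T_{0\perp}$ equals $4\nu e^{-\nu|y|+i\tau y}$, up to a constant phase and a relative error $O(\epsilon^2)$.

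On these intervals, the only term of order $\epsilon$ in $\partial_\delta\mathcal E$ is $-e_3\wedge\partial_y^2[\nabla G^\theta(z_0)]$, where $G^\theta=G\circ\mathcal R_\theta$ is viewed as a function of $T_\perp$. The coefficient of $e^{-2i\theta}$ in $\nabla G^\theta(z)=2\partial_{\bar z}G^\theta$ is $h(|z|/\epsilon)\bar z$, with $h=2\gamma+r\gamma'/2$. Therefore
$$(f_1)_{-2}=-\overline{\upsilon_\pm}e^{-i\tau y}\partial_y^2\big[h(|z_0|/\epsilon)\overline{z_0}\big]+O(\epsilon^2).$$
Let $\hat\gamma(\xi)=\int\gamma(r)r^{i\xi}dr$, so that $\hat h=\frac12(3-i\xi)\hat\gamma$. We integrate by parts twice, which produces the factor $k_\pm^2$, and change variables by $r=4\nu e^{-\nu|y|}/\epsilon$. This gives
$$a_\pm=\epsilon\big(C_\pm\hat\gamma(\xi_\pm)+C'_\pm\hat\gamma(-\xi_\pm)\big)+O(\epsilon^2),\qquad\xi_\pm=(2\tau\pm\kappa)/\nu,$$
where $|C_\pm|$ and $|C'_\pm|$ are comparable to $1$ and independent of $\epsilon$.

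On $I$ we have $\xi_+\in[\frac32,3]$ and $|\xi_-|\le1$. Fourier transforms of test functions are dense in $C_0(\R)$, so we can take $\hat\gamma$ as close as we wish to $1$ on $[\frac32,3]$ and to $0$ on $[-3,1]$. For small $\epsilon$ we get $a_+\ne0$ on $I$, with $|a_-/a_+|$ as small as we wish. Since $\kappa>3\tau$ at $\tau=\frac14$, \eqref{H} follows.
\end{proof}

\section{The region near the soliton}\label{s3}

On $|y|\le R$ we use the norms $\|w\|_{X^s}=\sup_y(\|w\|_{H^{s+1/2}}+\|w_y\|_{H^s})$. We consider the problem, with unknowns $w$ and $\alpha\in\R^2$,
\begin{equation}\label{lin}
\left\{\begin{aligned}&\mathcal L_\K w=f+\alpha_1iQ'+\alpha_2Q,\qquad(w_y\pm\Lambda w)(\pm R)=\phi_\pm,\\
&\textstyle\int\Re(\Av w)\,Q\,dy=\int\Im(\Av w)\,Q'dy=0.\end{aligned}\right.
\end{equation}

\begin{lemma}\label{inner}
There is $\epsilon_0>0$ such that the following holds for all large $R$. Let $\K(\theta,y)$ have trace zero, be equal to $i$ for $|y|\ge R_0$, and satisfy $\|\K-i\|_{W^{2,\infty}}+\|\K-i\|_{L^\infty H^3}\le\epsilon_0$. Assume that all $\theta$-derivatives of $\K,\K_y,\K_{yy},f,\phi_\pm$ are bounded. Then \eqref{lin} has a unique solution smooth in $\theta$, and, with a constant independent of $R$,
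$$\|w\|_{X^3}+|\alpha|\lesssim\|f\|_{L^1H^3}+\|\phi_\pm\|_{H^3}.$$
\end{lemma}
\begin{proof}
Let $d=\sqrt{\det\K}$ and $\mathbf S=\frac12(1-d^{-1}\K i)$. Since $\K^2=-d^2$, we have $\K\mathbf S=d\,\mathbf Si$. So $v=\mathbf S^{-1}w$ solves
$$v_{yy}=d\Lambda^2v-Q^2v+\tfrac12Q^2\bar v+\mathbf S^{-1}(f+\alpha_1iQ'+\alpha_2Q)+O(\epsilon_0)\mathbf 1_{|y|\le R_0}(|v|+|v_y|),$$
with the same boundary conditions. We project this equation on the harmonics $|n|\le M$, where $M\le\infty$. Then $d$ becomes a self-adjoint operator $B^2$, with $B=1+O(\epsilon_0)$ and $B_y=O(\epsilon_0)$. Since $|\Lambda_n-\Lambda_{n'}|\lesssim|n-n'|^{1/2}$, the commutator $[\Lambda,B^2]$ has norm $O(\epsilon_0)$ on $L^2$. By power series the same holds for $[\Lambda,B]$ and $[\Lambda,B^{1/2}]$. Hence $\Re\langle B\Lambda Z,Z\rangle\ge-C\epsilon_0\mathbf 1_{|y|\le R_0}\|Z\|^2$.

The functions $Z_\pm=v_y\pm B\Lambda v$ satisfy
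$$\partial_yZ_\pm\mp B\Lambda Z_\pm=v_{yy}-B^2\Lambda^2v-B[\Lambda,B]\Lambda v\pm B_y\Lambda v .$$
We estimate $Z_+$ starting from $y=R$:
\begin{equation}\label{Z}
\|Z_+(y)\|_{L^2}\lesssim\|\phi_+\|_{L^2}+\|f\|_{L^1L^2}+|\alpha|+\epsilon_0\|v\|_{X^0}+\int_y^RQ^2\|v\|_{L^2}dy' .
\end{equation}
The function $Z_-$ is estimated in the same way from $y=-R$. Testing the equation against $Q$ and $iQ'$ gives $|\alpha|\lesssim\|f\|_{L^1L^2}+(\epsilon_0+Q(R))\|v\|_{X^0}$.

We claim that $\|v\|_{X^0}\lesssim\|f\|_{L^1L^2}+\|\phi_\pm\|_{L^2}$, uniformly in $M$. Otherwise there is a sequence with $\|v\|_{X^0}=1$, along which $\epsilon_0$, $1/R$ and the data tend to zero. A subsequence converges in $C_{loc}(\R;L^2)$. By \eqref{Z} the limit is nonzero and each of its harmonics is outgoing. It solves $\mathcal L_iv=0$ and satisfies the two orthogonality conditions. This contradicts Lemma \ref{kernel}.

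For finite $M$ we have a linear boundary value problem for an ordinary differential system, with as many conditions as unknowns. So uniqueness gives existence. When we apply $\partial_\theta^j$, the commutators are bounded by $C_j(\|v\|_{L^\infty H^j}+\|v\|_{X^{j-1}})$. By interpolation and induction we get bounds in every $X^j$, uniform in $M$, and we let $M\to\infty$. Finally we apply the $X^0$ estimate to $\partial_\theta^jw$ for $j\le3$. The commutators $[\partial_\theta^j,\K]w_\theta$ are $O(\epsilon_0)\|w\|_{X^3}$ in $L^1L^2$, and are absorbed.
\end{proof}

\section{The outgoing waves}\label{s4}

For $y\ge R$ the tangent will stay close to $e_3$, where $F$ is Euclidean. The region $y\le-R$ is reduced to this one by changing the signs of $y$ and $\tau$, so in this section $|\tau|\in I$.

We write $\dot T=T_\theta+e_3\wedge T$, and the same for $N$. Given $\sigma\in\R$, consider the system
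\begin{equation}\label{fr}
T_y=\Re(\bar qN),\quad N_y=-qT,\quad\dot T=\Re(\bar\eta N),\quad\dot N=-\eta T+i\big(\tfrac12|q|^2-1-\sigma\big)N,
\end{equation}
with $\eta=iq_y-Yq$. It implies $\dot T+YT_y=T\wedge T_{yy}$, and its compatibility condition is
\begin{equation}\label{q}
\eta_y=i(D+1+\sigma)q-\tfrac i2|q|^2q .
\end{equation}
We use $Y\ge Y_R=bR-c$ as a variable, with $'=\partial_Y$. In this section $L^2$ norms are taken with respect to $dY$. For $q=e^{-iY^2/4b}W$, equation \eqref{q} becomes
\begin{equation}\label{W}
b^2W''+\big(\tfrac14Y^2-D-1-\sigma+\tfrac{ib}2\big)W+\tfrac12|W|^2W=0 .
\end{equation}

Let $K$ be a fixed constant, $|\sigma|\le K\delta^2$, and $a\in\mathbb C$ with $|a|\le K$. Put $p_n=\frac14Y^2-n-1-\sigma$, and $k_n=\sqrt{p_n}$ for $n\le-2$. Note that $p_n(Y_R)=-\Lambda_n^2+O(bR)$. We define
$$W_*=\sqrt b\,\rho\,e^{iS-2i\theta},\qquad(k_{-2}\rho^2)'=-\tfrac12\rho^2,\qquad S'=\frac{k_{-2}}b+\frac{\rho^2}{4k_{-2}},\qquad W_*(Y_R)=\delta ae^{-2i\theta}.$$
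Then $\rho\lesssim(1+|Y|)^{-1}$, and $W_*$ solves \eqref{W} up to an error $O(b^{5/2}(1+|Y|)^{-3})$. The linearization of \eqref{W} at $W_*$, divided by $b$, is the operator $\mathcal P$ given by
$$(\mathcal Pe)_n=P_ne_n+\rho^2e_n+\tfrac12\rho^2e^{2iS}\,\overline{e_{n'}},\qquad P_n=b^{-1}(b^2\partial_Y^2+p_n)+\tfrac i2,\qquad n'=-4-n .$$
We set $\tn e=\|e\|_{L^2H^{11/4}}+b^{3/8}\|e\|_{L^\infty H^2}$.

\begin{lemma}\label{outlin}
For small $\delta$, the problem $\mathcal Pe=f$, $e(Y_R)=h$ has a unique square integrable solution, and
\begin{align*}
\tn e&\lesssim\|f\|_{L^2H^{11/4}}+\|h\|_{H^3},\\
\|be'(Y_R)+\Lambda h\|_{H^{5/2}}&\lesssim\|f\|_{L^2H^{11/4}}+o(1)\|h\|_{H^3}.
\end{align*}
\end{lemma}
\begin{proof}
\emph{Step 1: the operators $P_n$.} A Schr\"odinger operator whose potential is bounded below by $-C(1+Y^2)$ is in the limit point case at infinity \cite[Theorem X.8]{RS}. Hence $P_n$, with the Dirichlet condition, has an inverse of norm at most $2$. Moreover $P_n\Omega_n=0$ has a unique $L^2$ solution with $\Omega_n(Y_R)=1$. Let $\mu_n=b\Omega_n'(Y_R)$. If $u$ and $P_nu$ are in $L^2$, then
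\begin{equation}\label{green}
(bu'-\mu_nu)(Y_R)=-\int\Omega_nP_nu,\qquad\tfrac12\|u\|^2=b\,\Im(\bar uu')(Y_R)+\Im\int\bar uP_nu .
\end{equation}
We compare $\Omega_n$ with the functions
$$u_n=\Big(\frac{k_n(Y_R)}{k_n}\Big)^{1/2}\exp\int_{Y_R}^Y\Big(\frac{ik_n}b-\frac1{4k_n}\Big)\quad(n\le-2),\qquad u_n=e^{-\Lambda_n(Y-Y_R)/b}\quad(n\ge0).$$
In the first case $|u_n|\lesssim1$, $\|u_n\|^2=2k_n(Y_R)$ and $|P_nu_n|\lesssim b|u_n|/k_n^2$. In the second case $\|u_n\|+\|P_nu_n\|\lesssim R\sqrt b$. Since $\|\Omega_n-u_n\|\le2\|P_nu_n\|$, we obtain from \eqref{green}, uniformly in $n$,
\begin{equation}\label{weyl}
\mu_n=-\Lambda_n+o(1),\quad\|\Omega_n\|\lesssim\langle n\rangle^{1/4},\quad\|\rho^2\Omega_n\|\lesssim1,\quad\|\Omega_n\|=o(1)\ \text{ if }n\ge0 .
\end{equation}

\emph{Step 2: the coupled system.} The problem splits into the pairs $\{n,n'\}$ with $n\le-2$. Either $n=n'=-2$, or $n'\ge0$. In this step $e,f,h$ denote the components in one pair. Consider a sequence along which $\delta\to0$, $\|f\|\to0$, $\|e\|\le1$ and $\langle n\rangle^{1/4}|h|\le1$. We claim that
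\begin{enumerate}
\item[(a)] $\langle n\rangle^{-1/4}|be'(Y_R)+\Lambda h|\to0$;
\item[(b)] if moreover $\langle n\rangle^{1/4}|h|\to0$, then $\|e\|\to0$.
\end{enumerate}
We may pass to subsequences, so we assume that the bounded parameters converge. For a component $n'\geq0$, (a) follows from \eqref{green} and \eqref{weyl}. By the same formulas, (b) follows once we know that
$$\mathcal I=\int\rho^2e^{2iS}\,\overline{e_n}\,\overline{e_{n'}}\,dY\longrightarrow0 .$$
Since $\rho$ decays, it suffices to prove this on bounded intervals.

Suppose first that $n\to-\infty$. Then (a) follows from $\|\rho^2\Omega_n\|\lesssim1$. The function $u=e_{n'}-h_{n'}\Omega_{n'}$ vanishes at $Y_R$, and $u$ and $P_{n'}u$ are bounded in $L^2$. Multiplying $P_{n'}u$ by $b\varphi^2\bar u$, with $\varphi$ a fixed cut-off, gives $\int|p_{n'}|\varphi^2|u|^2\lesssim b$. So $e_{n'}\to0$ in $L^2_{loc}$, and $\mathcal I\to0$.

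Suppose now that $n$ is fixed. Let $k=k_n$ and $bS_n'=k$, and write
$$e_n=k^{-1/2}(A_+e^{iS_n}+A_-e^{-iS_n}),\qquad be_n'=ik^{1/2}(A_+e^{iS_n}-A_-e^{-iS_n}).$$
Then
\begin{equation}\label{A}
A_\pm'=\frac{k'}{2k}A_\mp e^{\mp2iS_n}\pm\frac{e^{\mp iS_n}}{2ik^{1/2}}\Big(f_n-(\tfrac i2+\rho^2)e_n-\tfrac12\rho^2e^{2iS}\overline{e_{n'}}\Big).
\end{equation}
The initial values are bounded, by \eqref{green}. So $A_\pm$ are bounded in $H^1_{loc}$ and converge locally uniformly.

If $n\le-4$, let $\Psi=2S\pm S_n$. Since $p_n+p_{n'}=2p_{-2}$, we have
$$(b\Psi')^2-p_{n'}=2(k_{-2}\pm k_n)^2+O(b),$$
which stays away from zero on bounded intervals. For a test function $\varphi$,
$$(b^2\partial_Y^2+p_{n'})(\varphi e^{i\Psi})=(p_{n'}-(b\Psi')^2)\varphi e^{i\Psi}+O(b),$$
while $(b^2\partial_Y^2+p_{n'})e_{n'}=O(b)$ in $L^2$. Hence $e^{i\Psi}\overline{e_{n'}}$ tends weakly to zero. This proves that $\mathcal I\to0$, and the last term in \eqref{A} disappears in the limit. If $n=-2$, then $e^{i(S-S_n)}$ converges locally uniformly, and that term survives only in the equation for $A_+$.

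In both cases the limit satisfies $(|A_-|^2)'=|A_-|^2/(2k)$. It also satisfies $\int|A_-|^2/k\le1$. As $k\sim Y/2$, this forces $A_-=0$, which is (a). Finally let $n=-2$ and $h\to0$. The limit of $A_+$ solves a homogeneous real-linear equation of first order with zero initial value. So $e_n\to0$ locally uniformly, and $\mathcal I\to0$. The claim is proved.

Arguing by contradiction, (b) gives $\|e\|\lesssim\|f\|+\langle n\rangle^{1/4}|h|$. Using (a) when $f=0$, and \eqref{green} when $h=0$, we get
$$|be'(Y_R)+\Lambda h|\lesssim\langle n\rangle^{1/4}\|f\|+o(1)\langle n\rangle^{1/2}|h| .$$
The terms with $\rho^2$ are relatively compact, so uniqueness implies existence. Summing over the pairs gives the lemma, except for the $L^\infty$ bound.

\emph{Step 3: the $L^\infty$ bound.} Let $u$ be real, $b^2u''+p_nu=b\tilde f$, and $\mathsf N=\|u\|+\|\tilde f\|+|u(Y_R)|+|bu'(Y_R)|$. It suffices to show that
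\begin{equation}\label{sup}
M:=\sup|u|\lesssim\langle n\rangle^{1/2}b^{-3/8}\mathsf N,
\end{equation}
and to apply this to $\Re e_n$ and $\Im e_n$.

Let $E=b^2u'^2+p_nu^2$, so that $E'=p_n'u^2+2b\tilde fu'$. Let $Y_n=4\langle n\rangle^{1/2}$. On $[Y_R,Y_n]$, interpolation gives $\|bu'\|^2\lesssim\langle n\rangle\mathsf N^2$, and hence $|E|\lesssim\langle n\rangle\mathsf N^2$. For $Y\ge Y_n$ we have $p_n\ge Y^2/8$ and $(\sqrt{E/p_n})'\le|\tilde f|/\sqrt{p_n}$, so $|u|\lesssim\mathsf N$ there.

We may thus assume that $M$ is attained at an interior point of $[Y_R,Y_n]$, where $|p_n|M^2=|E|$. If $|p_n|\ge b^{1/2}$ at this point, \eqref{sup} follows. Otherwise, consider an adjacent interval of length $l=\epsilon b^{3/4}\langle n\rangle^{-1/2}$, with $\epsilon$ a small constant. On it $b^2u'^2\lesssim\langle n\rangle\mathsf N^2+b^{1/2}M^2$, so $u$ varies by at most $C(b^{-1/4}\mathsf N+\epsilon M)$. Either $M\lesssim b^{-1/4}\mathsf N$, or $|u|\ge M/2$ on the interval and $lM^2\lesssim\mathsf N^2$. Both alternatives give \eqref{sup}.
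\end{proof}

\begin{lemma}\label{outer}
Let $\|h-\delta ae^{-2i\theta}\|_{H^3}<K\delta^{15/8}$. For $C$ large and $\delta$ small, \eqref{W} has a unique solution with $W(Y_R)=h$ and $\tn{W-W_*}\le C\delta^{15/8}$. The quantity $\mathcal B(h)=bW'(Y_R)+\Lambda h$ satisfies
$$\|\mathcal B(h)\|_{H^{5/2}}=o(\delta^{15/8}),\qquad\|\mathcal B'(h)\|_{H^3\to H^{5/2}}=o(1).$$
For fixed parameters, the maps $h\mapsto W$ and $h\mapsto\mathcal B(h)$ are smooth, have bounded derivatives of every order, and commute with small translations in $\theta$. The value $\mathcal B(h)$ depends continuously on the parameters and on $h$, for the weak topologies.
\end{lemma}
\begin{proof}
The function $e=W-W_*$ must solve
$$\mathcal Pe=O(\delta^3)-\frac1{2b}\big(2W_*|e|^2+\overline{W_*}e^2+|e|^2e\big),$$
where the first term is measured in $L^2H^{11/4}$. On the ball $\tn e\le C\delta^{15/8}$ we have $\|e\|_{L^\infty H^2}\lesssim\delta^{9/8}$. We use the inequality $\|uv\|_{H^s}\lesssim\|u\|_\infty\|v\|_{H^s}+\|u\|_{H^s}\|v\|_\infty$ for each $Y$. It shows that the nonlinear term, as a map from the ball to $L^2H^{11/4}$, has Lipschitz constant $O(\delta^{-2}\cdot\delta\cdot\delta^{9/8})=O(\delta^{1/8})$.

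Lemma \ref{outlin} and the contraction principle give the solution and its smooth dependence on $h$. They also give the bounds on $\mathcal B$, since $(bW_*'+\Lambda W_*)(Y_R)=O(R\delta^3)$. The solution lies in the ball of half the radius, so the commutation with translations follows from uniqueness. Continuity follows from uniqueness and local compactness.
\end{proof}

If $h$ is smooth, the commutation with translations shows that all $\theta$-derivatives of $W$ belong to $L^2H^{11/4}\cap L^\infty H^2$.

\section{Construction of the profile}\label{s5}

By \eqref{H} we can fix $0<\beta_1<\beta_2$ such that
\begin{equation}\label{beta}
4\nu\beta_1<\kappa(|a_+|^2+|a_-|^2)<4\nu\beta_2\quad\text{on }I .
\end{equation}
We look for $\beta\in[\beta_1,\beta_2]$, $\tau\in I$ and $w=\delta w_1+v$, with $\|v\|_{X^3}\le\delta^{15/8}$.

\subsection{The matching conditions}
At $y=R$, let $z$ be the coordinate of $T$ defined by \eqref{stereo} with $(e_3,e_1+ie_2)$ in place of $(T_0,N_0)$. Up to errors of size $O(\delta^3)$, together with their derivatives with respect to $(w,w_y)$,
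\begin{equation}\label{zw}
z=\upsilon_+e^{i\tau R}w,\qquad z_y=\upsilon_+e^{i\tau R}(w_y+i\tau w).
\end{equation}
Let $m=(1+|z|^2/4)^{-1}$ and $\dot z=z_\theta+iz$, and let $\tilde N(z)$ be the frame with $\tilde N\cdot dT=m\,dz$. One computes
$$\dot T=\Re(\overline{m\dot z}\,\tilde N),\qquad\dot{\tilde N}=-m\dot z\,T+i\big(\tfrac m2\Im(\bar z\dot z)-1\big)\tilde N .$$
We define a constant $\sigma$ and a periodic function $\omega$ of mean zero by
$$\omega_\theta+\sigma=\tfrac12m^2|z_y|^2-\tfrac m2\Im(\bar z\dot z).$$
Then $|\sigma|+\|\omega\|_{H^{7/2}}\lesssim\delta^2$. The frame $(T,e^{i\omega}\tilde N)$ satisfies the last two equations of \eqref{fr} at $y=R$, with $q$ and $\eta$ replaced by
$$q_0=me^{i\omega}z_y,\qquad\eta_0=me^{i\omega}\dot z .$$

By \eqref{w1}, Lemma \ref{outer} applies to $h=e^{iY_R^2/4b}q_0$, with an amplitude $a$ that does not depend on $v$. It gives a solution $q$ of \eqref{q} with $q(R)=q_0$. The mismatch is
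$$\mathsf d:=\eta(R)-\eta_0=(\tau-i\Lambda-\tfrac12bR)q_0-\eta_0+ie^{-iY_R^2/4b}\mathcal B(h).$$
If $\mathsf d=0$, we integrate the first two equations of \eqref{fr} from $y=R$. By compatibility the last two then hold for all $y\geq R$. This extends $T$ to $y\ge R$, periodically in $\theta$ and with matching values of $T$ and $T_y$.

Since $D+1=(\tau-i\Lambda)(\tau+i\Lambda)$, \eqref{zw} shows that the main part of $\mathsf d$ is
$$(\tau-i\Lambda)z_y-i(D+1)z\simeq\upsilon_+e^{i\tau R}(\tau-i\Lambda)(w_y+\Lambda w).$$
Moreover $|\tau-i\Lambda_n|\gtrsim\langle n\rangle^{1/2}$. So $\mathsf d=0$ is equivalent to $(w_y+\Lambda w)(R)=\phi_+(w)$, where
$$\phi_+(w)=(w_y+\Lambda w)(R)-\overline{\upsilon_+}e^{-i\tau R}(\tau-i\Lambda)^{-1}\mathsf d .$$
Apart from $\mathcal B$, the terms that remain in $\phi_+$ are $O(R\delta^3)$ in $H^3$. Lemma \ref{outer} gives
\begin{equation}\label{phi}
\|\phi_+(w)\|_{H^3}=o(\delta^{15/8}).
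\end{equation}
If the value of $\sigma$ in \eqref{W} is frozen, $\phi_+$ is a smooth function of $(w,w_y)(R)\in H^{7/2}\times H^3$ with values in $H^3$. It commutes with small translations, which do not change $\sigma$, and its first derivative has norm $o(1)$. We define $\phi_-$ at $y=-R$ in the same way.

\subsection{The fixed point}
Given $(\tilde v,\beta,\tau)$, let $\tilde w=\delta w_1+\tilde v$. Let $(w,\alpha)$ solve \eqref{lin} with
$$\K=\K(\theta,y,\tilde w),\qquad f=\delta f_1+\mathcal N(\theta,y,\tilde w,\tilde w_y),\qquad\phi_\pm=\phi_\pm(\tilde w).$$
Assume that $\tilde v$ is smooth in $\theta$, $\|\tilde v\|_{X^3}\le\delta^{15/8}$ and $\|\tilde v_{yy}\|_{L^\infty H^2}\le1$. Then Lemma \ref{inner} applies. The function $v=w-\delta w_1$ solves \eqref{lin} with source $\mathcal N-\delta(\K-i)\partial_\theta w_1$ and boundary data $\phi_\pm+O(\delta^4)$. By \eqref{N} and \eqref{phi},
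\begin{equation}\label{ball}
\|v\|_{X^3}+|\alpha|\lesssim R\delta^2+o(\delta^{15/8})=o(\delta^{15/8}).
\end{equation}
The equation then gives $\|v_{yy}\|_{L^\infty H^2}\le1$.

For higher derivatives we apply Lemma \ref{inner} to $\partial_\theta^jw$. The top derivatives of $\tilde w$ enter $\partial_\theta^j\mathcal N$ and $\partial_\theta^j\phi_\pm$ only through the first derivatives of these maps, which have norm $O(R\delta)$ and $o(1)$ whatever $j$ is. The commutator $[\partial_\theta^j,\K]w_\theta$ is bounded linearly by the $L^\infty H^3$ norms of $\partial_\theta^jw$ and $\partial_\theta^j\tilde w$. As $X^3$ controls $H^{7/2}$, it is handled by interpolation. Thus
$$\|\partial_\theta^jv\|_{X^3}\le\tfrac12\|\partial_\theta^j\tilde v\|_{X^3}+C_j,$$
where $C_j$ depends on $\delta$ and on the bounds for the derivatives of lower order.

We can therefore choose inductively bounds for all $\|\partial_\theta^jv\|_{X^3}$, and then for all $\|\partial_\theta^jv_{yy}\|_{L^\infty H^2}$, that are preserved by $\tilde v\mapsto v$. Together with the two bounds assumed above, they define a compact convex subset $\mathcal K$ of $C^1([-R,R];C^\infty)$. Set
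$$d_1=\delta^{-2}\big(\alpha_1\|Q'\|_2^2+\tau\alpha_2\|Q\|_2^2\big),\qquad d_2=-\delta^{-2}\alpha_2\|Q\|_2^2,$$
and let $\Pi$ be the projection of $\R^2$ onto the rectangle $[\beta_1,\beta_2]\times I$. The map
$$(\tilde v,\beta,\tau)\longmapsto\big(v,\ \Pi(\beta+d_1,\tau+d_2)\big)$$
sends $\mathcal K\times[\beta_1,\beta_2]\times I$ into itself. It is continuous, by uniqueness and compactness. By the Schauder--Tychonoff theorem it has a fixed point.

\subsection{The balance of length and impulse}
It remains to remove the multipliers.

\begin{lemma}\label{balance}
At the fixed point, $d_1=\kappa(|a_+|^2+|a_-|^2)-4\nu\beta+o(1)$ and $d_2=\kappa H(\tau)+o(1)$.
\end{lemma}
\begin{proof}
By \eqref{core}, on $|y|\le R$ we have
\begin{equation}\label{Ea}
\mathcal E=\Re(\bar\zeta N_0)+O(\delta|\alpha|Q),\qquad\zeta=\alpha_1Q'-i\alpha_2Q .
\end{equation}
At $y=\pm R$ we have $V=\nn=T$. There, up to errors $O(\delta^{15/8})$, $T_\perp$ is a multiple of $e^{-2i\theta}$ of modulus $\delta|a_\pm|$, and $\partial_yT_\perp=ik_\pm T_\perp$.

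Averaging the third component of \eqref{E} gives
\begin{equation}\label{flux}
\Phi_y=b\Av(1-V_3)-\Av\mathcal E_3,\qquad\Phi:=\Av\big(Y(1-V_3)+(\nn\wedge\nn_y)_3\big).
\end{equation}
We have $\Phi(\pm R)=(k_\pm-\tau)\delta^2|a_\pm|^2+o(\delta^2)$. Integrating and using \eqref{sol2},
\begin{equation}\label{law1}
\kappa\delta^2(|a_+|^2+|a_-|^2)-4\nu b=-\int\Av\mathcal E\cdot e_3\,dy+o(\delta^2).
\end{equation}
By \eqref{sol1} and \eqref{Ea}, the right-hand side is $\delta^2d_1+o(\delta^2)$.

For the impulse, let $\mathcal F=\int_0^y\mathcal E_\perp$. The operator $\partial_\theta+i-b$ is invertible on $\pi$-periodic functions, so we can define $U$ by
$$\dot U-bU=(\nn\wedge\nn_y)_\perp-YV_\perp+\mathcal F,\qquad\dot U=U_\theta+iU .$$
Differentiating in $y$ shows that $U_y=V_\perp$, and \eqref{sol1} gives $U=U_0+O(\delta)$. Integration by parts in $\theta$ yields $\partial_y\Av\Im(\bar U\dot U)=-2\Av\Im(\overline{\dot U}U_y)$. Since $(\nn\wedge\nn_y)\wedge V=\nn_y$, we obtain
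$$\partial_y\Av\big(\Im(\bar U\dot U)+2\nn_3\big)=-2b\Av\Im(\bar UU_y)-2\Av\Im(\bar{\mathcal F}U_y).$$
At $y=\pm R$, using $k_\pm(c-k_\pm)=-1$, we find $U=T_\perp/(ik_\pm)$ and $\dot U=-iU$, up to $O(\delta^{15/8})$. So the average on the left equals $2-(1+k_\pm^{-2})\delta^2|a_\pm|^2+o(\delta^2)$, and $1+k_\pm^{-2}=2\kappa(\kappa\mp\tau)$. In the last term we replace $U$ by $U_0$ and integrate by parts. With \eqref{sol2} this gives
\begin{equation}\label{law2}
\kappa\delta^2\big((\kappa-\tau)|a_+|^2-(\kappa+\tau)|a_-|^2\big)-8\nu\tau b=\int\Av\mathcal E\cdot(e_3\wedge X_0)\,dy+o(\delta^2).
\end{equation}
We subtract $2\tau$ times \eqref{law1}. By \eqref{sol1} and \eqref{Ea},
$$\kappa\delta^2H(\tau)=\int\Av\mathcal E\cdot(T_0\wedge T_0')\,dy+o(\delta^2)=\delta^2d_2+o(\delta^2).\qedhere$$
\end{proof}

By Lemma \ref{balance}, \eqref{beta} and \eqref{H}, if $(\beta,\tau)$ were on a side of the rectangle, then $(d_1,d_2)$ would point strictly inward across that side. This is impossible at a fixed point. So $(\beta,\tau)$ is interior, $d_1=d_2=0$, and $\alpha=0$.

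We have obtained a profile $T(\theta,y)$ for all $y\in\R$. It solves \eqref{E} for $|y|\le R$, and \eqref{fr} for $|y|\ge R$.

\section{Asymptotic behavior in space of the profile}\label{s6}

\begin{lemma}\label{far}
We have $|T-T_0|\lesssim\delta$ for all $(\theta,y)$, and $T$ is a smooth solution of \eqref{E}. For $|y|\ge R$, all the functions $(Y\partial_y)^l\partial_y^j\partial_\theta^kT$ are bounded, with bounds that may depend on $\delta$.
\end{lemma}
\begin{proof}
It suffices to consider $y\ge R$. Norms without index are those of $L^2$ in $\theta$. By Lemma \ref{outer}, $\|q\|_{L^\infty H^2}\lesssim\delta$ and $\int\|q\|_{H^2}^2dy\lesssim1$. All $\theta$-derivatives of $q$ are bounded and square integrable.

Let $u=\partial_\theta^kq$. From \eqref{q} and $\partial_\theta^k\eta=iu_y-Yu$ we get
$$\frac d{dy}\Big(\|\partial_\theta^k\eta\|^2-\langle(D+1+\sigma)u,u\rangle\Big)=-\Re\big\langle i\partial_\theta^k(|q|^2q),\partial_\theta^k\eta\big\rangle .$$
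The function $\|\partial_\theta^k(|q|^2q)\|$ is integrable in $y$, and its integral is $O(\delta)$ for $k=0$. So all $\partial_\theta^k\eta$ are bounded, and $\|\eta\|\lesssim\delta$.

Now $|\partial_\theta(\mathcal R_\theta T)|=|\eta|$, and $(\mathcal R_\theta T)_\perp$ changes sign when $\theta$ increases by $\pi$. Hence $|T_\perp|\lesssim\delta$, and by continuity $T=e_3+O(\delta)$. There $F$ is Euclidean, so $T$ solves \eqref{E} on the whole line. It is smooth in $\theta$, and by the equation it is smooth in $y$.

Next we show that all derivatives of $q$ are bounded, by induction on the number of $y$-derivatives and then on the number of $\theta$-derivatives. Let $u=\partial_\theta^k\partial_y^jq$; we want to bound $u_y$. We have
$$iu_{yy}-Yu_y=\mathsf g:=i(D+1+\sigma)u+(j+1)bu-\tfrac i2\partial_\theta^k\partial_y^j(|q|^2q),$$
and $\mathsf g$ is bounded by the induction hypothesis. For $Y\ge1$, the function $r=u_y+\mathsf g/Y$ satisfies
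$$r_y=-iYr+Y^{-1}\big(i(D+1+\sigma)+(j+1)b\big)r+O\big(Y^{-1}|q|^2|r|\big)+O(Y^{-1}).$$
Therefore
$$\frac d{dy}\|r\|\ge\frac{(j+1)b-C\|q\|_\infty^2}Y\|r\|-\frac CY .$$
As $\|q\|_\infty^2$ is integrable, this implies that $\|r\|$ is bounded, provided that $\liminf Y^{-j-1}\|r\|=0$. For $j\ge1$ this condition holds because $(u_y+iYu)_y$ is bounded. For $j=0$ it holds because $u_y+iYu=-i\partial_\theta^k\eta$ is bounded and $u$ is square integrable. The induction is complete.

By \eqref{fr}, all derivatives of $T$ are bounded. Finally $YT_y=T\wedge T_{yy}-\dot T$ and $[\partial_y,Y\partial_y]=b\partial_y$. So $Y\partial_y$ preserves the algebra generated by the components of the derivatives of $T$, which gives the last statement.
\end{proof}

We now return to the variables \eqref{var}. From here on $\delta$ is fixed, and constants may depend on it, except in terms written $O(\delta)$. Let $\chi_*$ be the solution of \eqref{ABF2} for $t<0$ with $\partial_x\chi_*=\mathcal R_\theta V(\theta,y)$, and let $T_*$ be its unit tangent. Lemma \ref{far} and the equation give
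\begin{equation}\label{symb}
|\partial_t^k\partial_x^j\chi_*|\le C_{j,k}\big(|x|+\sqrt{|t|}\big)^{1-j-2k},\qquad j+k\ge1 .
\end{equation}
So $\chi_*$ extends continuously to $t=0$, and smoothly for $x\ne0$. We normalize it by $\chi_*(0,0)=0$. By periodicity in $\theta$,
\begin{equation}\label{dss}
T_*(\lambda^2t,\lambda x)=\mathcal R_\pi T_*(t,x),\qquad\lambda=e^{-\pi b}.
\end{equation}

\begin{lemma}\label{star}
The maximal curvature of $\chi_*(t)$ is comparable to $|t|^{-1/2}$. There is $c_0>0$ such that $|\chi_*(t,x)-\chi_*(t,x')|\ge c_0|x-x'|$. Moreover $\partial_x\chi_*(0,x)=e_3+O(\delta)$, and $T_*(0,x)$ has no limit as $x\to0^+$.
\end{lemma}
\begin{proof}
The first statement follows from \eqref{symb} and from $|T_y(\theta,0)|=2\nu+O(\delta)$.

Suppose that $X_0(y)=X_0(y')$ with $y\ne y'$. Then $y'=-y$, $y=2\nu\tanh\nu y$ and $e^{2i\tau y}=1$. This requires $\pi/\tau\le|y|<2$, which is impossible. So $X_0$ is embedded. As it is asymptotically straight, $|X_0(y)-X_0(y')|\ge2c_0|y-y'|$, uniformly for $\tau\in I$. The second statement follows because $V=T_0+O(\delta)$. So does the bound on $\partial_x\chi_*(0,x)$, since $|y|\to\infty$ as $t\to0$ when $x\neq0$.

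If $T_*(0,x)$ had a limit as $x\to0^+$, then by \eqref{dss} it would be equal to $e_3$ for all $x>0$. Then \eqref{symb} would give $T-e_3=O(Y^{-2})$ and $T_y=O(Y^{-1})$, so the flux $\Phi$ in \eqref{flux} would tend to zero as $y\to\infty$. But $\Phi$ is nondecreasing for $y\ge R$, and $\Phi(R)=\kappa\delta^2|a_+|^2+o(\delta^2)>0$.
\end{proof}

\section{Proof of Theorem \ref{th}}\label{s7}

\subsection{An approximate closed solution}
After a translation and a modification in a small ball, we may assume that $\Gamma$ contains a segment of the vertical axis, centered at $0$ and oriented upward. Near $0$ we replace it by $\varphi(x)\chi_*(0,x)+(1-\varphi(x))xe_3$, where $\varphi$ is a standard cut-off at a small scale. The derivative of this arc is $e_3+O(\delta)$, so the new curve $\Gamma_0$ is embedded. We parametrize it by $x\in\R/L\mathbb Z$, with $F(\partial_x\Gamma_0)=1$. It is smooth for $x\neq0$, and it equals $\chi_*(0,x)$ for $|x|\le4r$, for some $r>0$.

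For $x\neq0$, equation \eqref{ABF2} determines a formal Taylor series in $t$ with initial value $\Gamma_0$. By Borel's lemma this is the Taylor series of a smooth function on $|x|\ge r$. For $r\le|x|\le4r$ it is also the Taylor series of $\chi_*$. We glue the two functions with a cut-off, and obtain closed curves $\chi_a(t)$ with the following properties. They equal $\chi_*$ for $|x|\le2r$, they satisfy \eqref{symb}, and they solve \eqref{ABF} up to an error that is $O(|t|^\infty)$ in every $C^k$. By Lemma \ref{star}, for small $|t|$ they satisfy a uniform chord-arc bound.

The unit tangent $T_a$ avoids a neighborhood of some point of $\mathbb S^2$. Indeed, near $x=0$ it stays away from $-e_3$, and elsewhere it is close to the tangent of a fixed smooth arc. So we can choose a direct orthonormal basis of $T_a^\perp$ as a smooth function of $T_a$. We write it as a $3\times2$ matrix $E$.

\subsection{The correction}
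We look for a solution $\chi=\chi_a+Eu$, with $u\in\R^2$ small. The left-hand side of \eqref{ABF} is orthogonal to $\chi_x$, so the equation is equivalent to its projection by $E^T$. This projection reads
\begin{equation}\label{u}
u_t=J\big(Au_{xx}+h(t,x,u,u_x)\big),\qquad A=\varrho^{-1}E^TD^2F(\chi_x)E,\qquad\varrho=T_a\cdot\chi_x .
\end{equation}
Here $J$ is the rotation by $\pi/2$, $A$ is symmetric and positive, $\varrho$ does not depend on $u_x$, and $h_0=h(t,x,0,0)$ is $O(|t|^\infty)$.

We rescale each time interval $[-4^{1-k},-4^{-k}]$ to $[-4,-1]$. By \eqref{symb}, all derivatives of the coefficients of \eqref{u} are then bounded uniformly in $k$. Sobolev norms now refer to $x$. We claim that, as long as $\|u\|_{H^6}$ is below a fixed small constant,
\begin{equation}\label{en}
\sup_{[-4,-1]}\|u\|_{H^m}\le C_m\Big(\|u(-1)\|_{H^m}+\sup_{[-4,-1]}\|h_0\|_{H^m}\Big),\qquad m\ge6,
\end{equation}
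with $C_m$ independent of the length of the circle.

In the linearization of $E^T\partial_x\nabla F(\chi_x)$, the coefficient of the first derivative is $(\varrho A)_x$ plus a skew matrix. The term $E^T(\chi_x\wedge\chi_t)$ adds another skew matrix. Hence $v=\partial_x^mu$ solves
$$v_t=J(Av_{xx}+Bv_x)+\mathsf r,\qquad B=(m+1)A_x+\frac{\varrho_x}\varrho A+sJ,$$
where $s$ is a scalar and, by Moser's inequalities, $\|\mathsf r\|_{L^2}\lesssim\|u\|_{H^m}+\|h_0\|_{H^m}$.

Let $d=\det A$ and $\Theta=\varrho\,d^{(m-1)/2}$. Since $AJA=dJ$,
$$\frac d{dt}\int\Theta Av\cdot v=2\int v\cdot\big(\Theta AJB-(\Theta d)_xJ\big)v_x+O\big(\|u\|_{H^m}^2+\|h_0\|_{H^m}^2\big).$$
The skew part of $AJB$ is $\frac d2\operatorname{tr}(A^{-1}B)J$, and
$$\tfrac12\operatorname{tr}(A^{-1}B)=\tfrac{m+1}2(\log d)_x+(\log\varrho)_x=(\log\Theta d)_x .$$
So the matrix in the integral is symmetric, and one more integration by parts removes the derivative from $v$. Together with the immediate bound on $\frac d{dt}\|u\|_{L^2}^2$, this proves \eqref{en}.

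The estimate remains true, uniformly in $\epsilon$, if we add to \eqref{u} a term $\epsilon\,\partial_x^4u$ that is dissipative in the direction of integration. This gives the existence of smooth solutions for as long as $\|u\|_{H^6}$ stays small. Applied with $h_0=0$, the estimate also shows that smooth solutions of \eqref{ABF} are determined by their initial curve.

Let $u^{(j)}$ be the solution that vanishes at $t=-4^{-j}$, and integrate toward earlier times. Each dyadic interval costs a factor that depends only on $m$, while the error on the $k$-th interval is $O(2^{-kM})$ for every $M$. By a continuity argument there is a small $t_0$, independent of $j$, such that $u^{(j)}$ exists on $[-t_0,-4^{-j}]$ and
$$\|u^{(j)}(t)\|_{H^m}\le C_{m,M}|t|^M\qquad\text{for all }m\text{ and }M .$$
A subsequence converges to a solution $u$ on $[-t_0,0)$ with the same bounds.

\subsection{Conclusion}
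The curves $\chi=\chi_a+Eu$ solve \eqref{ABF}, and $\chi-\chi_a=O(|t|^\infty)$ in every $C^k$. After decreasing $t_0$, they are embedded and $\varepsilon$-close to $\Gamma$. Statements (i) and (ii) follow from \eqref{symb}, \eqref{dss} and Lemma \ref{star}.

For (iii), note that $|\partial_x^jT(0,x)|\lesssim|x|^{-j}$. We split the $k$-th Fourier integral of $T(0)$ at $|x|=1/|k|$ and integrate by parts twice in the outer part. This gives the bound $O(1/|k|)$, so the coefficients of $T_x(0)$ are bounded.

Since $T_*(0,\cdot)$ is not constant on $(0,\infty)$, there is $\varphi\in C_c^\infty(0,\infty)$ with $\int\varphi\,\partial_xT_*(0,x)\,dx\ne0$. By \eqref{dss}, the integral $\int\varphi(\lambda^{-2j}x)\,T_x(0,x)\,dx$ has this same value for all large $j$. If the Fourier coefficients of $T_x(0)$ tended to zero, Parseval's formula would show that this integral tends to zero as $j\to\infty$. This contradiction completes the proof of Theorem \ref{th}.\qed

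\end{document}
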